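\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\Sc}{\mathcal S}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\les}{\lesssim}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Rea}{Re}
\numberwithin{equation}{section}

\title[Generic time-dependent $N$-body systems]{Asymptotic completeness and dispersive estimates for generic time-dependent $N$-body systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

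\begin{document}
\begin{abstract}
We prove asymptotic completeness, the free $L^1\to L^\infty$ decay rate, and boundedness of Sobolev norms for $N$ particles in $\R^d$, $d\ge3$, interacting through generic time-dependent pair potentials of any size. Generic means open and dense in a $C^\infty$ topology, either among all potentials or among those with a given period.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Ionizing Hamiltonians}
Let $N\ge2$ particles of masses $m_1,\dots,m_N>0$ move in $\R^d$, $d\ge3$. With the center of mass removed, the configuration space is
$$
X=\Big\{x\in(\R^d)^N:\ \sum_i m_ix_i=0\Big\},\qquad n:=\dim X=d(N-1).
$$
In the metric $\sum_i2m_i|x_i|^2$ the Hamiltonian is
$$
H(t)=-\Delta+\sum_{i<j}V_{ij}(t,x_i-x_j).
$$

Fix $\mu>2$. A function $v(t,y)$ on $\R\times\R^d$ is \emph{admissible} if it is real, Borel, smooth in $y$, and $\langle y\rangle^{\mu+|\alpha|}\partial_y^\alpha v$ is bounded for every $\alpha$. We call $V=(V_{ij})$ admissible if every $V_{ij}$ is. We call it \emph{localized} if, in addition, all the $V_{ij}$ vanish for $|y|\ge R$, for some $R$.

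An admissible $V$ has a unitary propagator $U(t,s)$. We say that $H$ is \emph{ionizing} if it has the following three properties.

\smallskip
\noindent 1. For every $s$, the wave operators
$$
\Omega_\pm(s)=\operatorname*{s-lim}_{t\to\pm\infty}U(s,t)e^{i(t-s)\Delta}
$$
exist and are unitary on $L^2(X)$.

\noindent 2. For all $t\ne s$,
$$
\|U(t,s)f\|_{L^\infty}\le C|t-s|^{-n/2}\|f\|_{L^1}.
$$

\noindent 3. For every Schwartz function $f$ and every $r$, $\sup_{t,s}\|U(t,s)f\|_{H^r}<\infty$.
\smallskip

Property 1 is asymptotic completeness, with the free channel as the only channel. Property 2 implies all the Strichartz estimates, by \cite{keta}. A time-independent potential with a bound state shows that not every Hamiltonian is ionizing.

\subsection{Main result}
Let $\V$ be the space of real smooth $V=(V_{ij})$ such that each function
$$
\langle y\rangle^{\mu+|\alpha|}\partial_t^k\partial_y^\alpha V_{ij}(t,y)
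$$
is bounded and tends to zero as $|y|\to\infty$, uniformly in $t$. The suprema of these functions make $\V$ a Fr\'echet space. Let $\V_T$ be the subspace of potentials with period $T$.

\begin{theorem}[Main result]\label{main}
Let $N\ge2$, $d\ge3$, and $\mu>2$. There is an open dense set $\mathcal G\subset\V$ such that, for $V\in\mathcal G$, the Hamiltonian $H$ and the Hamiltonians of all its subsystems are ionizing. For every $T>0$, the set $\mathcal G\cap\V_T$ is open and dense in $\V_T$.

The density statements remain true within the class of potentials whose components all equal one even function of $y$.
\end{theorem}

In particular, generic time-periodic $N$-body systems are asymptotically complete. No smallness, sign, or spectral condition is assumed. The last assertion covers identical particles.

Moreover, a single small perturbation works for a whole bounded class of potentials, however they depend on time.

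\begin{theorem}\label{universal}
Fix $R,T>0$, constants $M_\alpha$, and a neighborhood $\mathcal O$ of zero in $\V$. There exists $W\in\mathcal O\cap\V_T$ such that $V+W$ gives an ionizing Hamiltonian for every admissible $V$ satisfying
$$
V_{ij}(t,y)=0\ \text{ for }|y|\ge R,\qquad |\partial_y^\alpha V_{ij}|\le M_\alpha\ \text{ for all }\alpha.
$$
\end{theorem}

Both theorems follow from Propositions \ref{consequences} and \ref{pulses}.

We do not decide whether the time-periodic systems outside $\mathcal G$ are asymptotically complete in the multichannel sense. We also do not treat $d\le2$ or $\mu\le2$.

\subsection{History of the problem}
For time-independent short-range potentials, asymptotic completeness was proved by Sigal--Soffer \cite{siso}; see also Graf \cite{graf}. These proofs use conservation of energy. When $V$ depends on time, one must also rule out an unlimited gain of energy through repeated collisions.

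For two particles and periodic potentials, completeness is due to Yajima \cite{yaj1} and Howland \cite{how}. Korotyaev \cite{kor} and Nakamura \cite{nak} treated three particles under additional hypotheses. For general $N$, M{\o}ller--Skibsted \cite{mosk} developed the spectral theory of the Floquet Hamiltonian. Recently Skibsted \cite{ski} studied scattering through a subspace of states of finite energy. To our knowledge, completeness for general $N$ has remained open.

The closest earlier result for general $N$ is that of Yajima \cite{yaj2}, who proved free scattering and boundedness of Sobolev norms for \emph{small} time-dependent pair potentials. The weak coupling method goes back to Iorio--O'Carroll \cite{iooc}, and Lavine \cite{lav} treated repulsive potentials. Hong \cite{hong} proved $N$-body Strichartz estimates for small interactions. The problem of removing smallness is raised in \cite{zhao}.

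For $N=2$, Property 2 goes back to Journ\'e--Soffer--Sogge \cite{jss} in the time-independent case. Rodnianski--Schlag \cite{rosc} proved it for a class of small time-dependent potentials in $\R^3$. Goldberg \cite{gol} obtained Strichartz estimates for large periodic potentials under a spectral assumption. Bourgain \cite{bou} studied the growth of Sobolev norms for general smooth time-dependent potentials. We know of no earlier theorem showing that Property 2 is generic among large potentials with arbitrary time dependence, even for $N=2$.

The decay of a bound state under weak forcing is described by the Fermi golden rule; see \cite{sowe}, and \cite{kiwe} for trains of pulses. Costin--Costin--Lebowitz--Rokhlenko \cite{cclr} proved generic ionization under periodic forcing of any size for a point interaction on the line.

Our method comes from Beceanu's paper on threshold singularities \cite{bec}, which builds on \cite{bec0} and \cite{bego}. There the Birman--Schwinger operator is inverted in a Wiener algebra of operator-valued kernels, and the Feshbach lemma confines any failure of invertibility to a finite-dimensional block. We make the same reduction, in an algebra that allows time dependence and potentials that do not decay in all directions of $X$. Then, instead of computing the singular part of the block, we perturb the potential so that it disappears.

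Several other ideas are borrowed.
\begin{itemize}
\item The parametrix built from subsystems is that of Weinberg \cite{wei}. Resolvent equations of this kind were used for generic time-independent systems in \cite{sig} and \cite{hag}.
\item The use of $\widehat V\in L^1$ in the Dyson series is from \cite{jss}.
\item Lemma \ref{wiener} is a version of the Wiener lemma for matrices in \cite{gkw}, \cite{bas}, and \cite{kur}.
\item A finite-rank absorbing term is used in \cite{bec0}.
\item Lemma \ref{escape} is a high-velocity estimate in the spirit of \cite{enwe}.
\end{itemize}

\section{Proof of the statements}
\subsection{Notations}
A \emph{cluster} is a set $a\subset\{1,\dots,N\}$ with at least two elements. The letter $b$ always denotes a pair. Let
$$
X^a=\{x\in X:\ x_i=0\text{ for }i\notin a\}.
$$
For $b=\{i,j\}$, $i<j$, put $y_b=x_i-x_j$. This is an invertible linear function of the orthogonal projection $x^b$ of $x$ onto $X^b$. The spaces $X^b$ of two different pairs meet only at zero. A sum of such spaces is the orthogonal sum of the $X^a$, where $a$ runs over the connected components of the graph formed by the pairs.

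For a function $v$ on $\R^d$ we write $v_b=v(y_b)$, and we write $V_b(t)=V_{ij}(t,y_b)$. The subsystem $a$ has the Hamiltonian $H^a=-\Delta+V^a$ on $L^2(X^a)$, where $V^a=\sum_{b\subset a}V_b$. Its propagator is $U^a$.

We also use the following notation:
\begin{itemize}
\item[$\ast$] $Y$ and $M$ are Euclidean spaces, $\Sc$ is the Schwartz space, and $D=-i\nabla$;
\item[$\ast$] $(f,g)=\int fg$ and $\langle f,g\rangle=\int\overline fg$;
\item[$\ast$] $\phi\otimes\psi$ is the operator $f\mapsto(\psi,f)\phi$;
\item[$\ast$] $\widehat f(\xi)=\int e^{-i\xi\cdot x}f(x)\,dx$, and $\|f\|_\F=(2\pi)^{-\dim Y}\|\widehat f\|_1$ for $f$ on $Y$;
\item[$\ast$] $q\ge0$ means that $q$ is a nonnegative real quadratic form;
\item[$\ast$] a \emph{tube} is a set $\{|y_b|\le R\}$;
\item[$\ast$] a function of $t$ is \emph{causal} if it vanishes for all sufficiently negative $t$.
\end{itemize}

\subsection{Auxiliary results}
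The free flow is unbounded on $L^1$ and on $L^\infty$. We replace these norms by two others, for which it is a contraction forward in time. For $f,g\in\Sc(Y)$ let
$$
\|g\|_\E=\sup_{q\ge0}\|e^{-iq(D)}g\|_\infty,\qquad
\|f\|_\B=\sup\{|(f,g)|:\ g\in\Sc,\ \|g\|_\E\le1\}.
$$
Let $\B(Y)$ be the completion of $\Sc(Y)$ in the second norm. It is a separable space of tempered distributions.

\begin{lemma}\label{norms}
\emph{(a)} Translations and multiplications by $e^{i\xi\cdot x}$ are isometries for both norms. The operators $e^{-iq(D)}$, $q\ge0$, are contractions for both. Furthermore,
$$
\|g\|_\infty\le\|g\|_\E\le\|g\|_\F,\qquad \|\widehat f\|_\infty\le\|f\|_\B\le\|f\|_1,\qquad \|g\|_\E=\sup_{\|f\|_\B\le1}|(f,g)|.
$$
\emph{(b)} For product functions on $Y\oplus M$,
$$
\|f(y)h(w)\|_\B\le\|f\|_\B\|h\|_\B,\qquad \|\psi(y)g(w)\|_\E\le\|\psi\|_\F\|g\|_\E.
$$
\emph{(c)} For $\tau>0$, $\|e^{i\tau\Delta}f\|_\E\le(4\pi\tau)^{-\dim Y/2}\|f\|_\B$.
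\end{lemma}

\begin{proof}[Proof of Lemma \ref{norms}]
(a) For $\E$, the first two statements follow from
$$
e^{-iq(D)}(e^{i\xi\cdot x}g)=e^{i\xi\cdot x-iq(\xi)}\big(e^{-iq(D)}g\big)(x-\nabla q(\xi))
$$
and the fact that sums of nonnegative forms are nonnegative. They pass to $\B$ by transposition.

The bounds on $\|g\|_\E$ are immediate and imply $\|f\|_\B\le\|f\|_1$. Testing $f$ against $e^{-i\xi\cdot x-\delta|x|^2}$, whose $\F$ norm is one, bounds $\widehat f$. Testing $g$ against $e^{-iq(D)}$ applied to an approximate identity gives the last formula.

(b) Let $G\in\Sc(Y\oplus M)$ and let $q\ge0$ be a form on $M$. For each $w$, the function $y\mapsto(e^{-iq(D_w)}G)(y,w)$ has $\E$ norm at most $\|G\|_\E$. Hence
$$
\Big\|\int f(y)G(y,\cdot)\,dy\Big\|_\E\le\|f\|_\B\|G\|_\E,
$$
and the first bound follows.

For the second, let $q\ge0$ be a form on $Y\oplus M$. Then
$$
e^{-iq(D)}\big(e^{i\eta\cdot y}g(w)\big)=e^{i\eta\cdot y}e^{-iq(\eta,D_w)}g,
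$$
and $q(\eta,\cdot)$ is a nonnegative form plus an affine function. The modulus is therefore at most $\|g\|_\E$. Integrate against $\widehat\psi(\eta)$.

(c) We have $e^{-iq(D)}e^{i\tau\Delta}f(x)=\lim_{\delta\downarrow0}(f,G_\delta(\cdot-x))$, where $\widehat{G_\delta}=e^{-iq(\xi)-(\delta+i\tau)|\xi|^2}$. Given $q'\ge0$, diagonalize $q+q'+\tau|\xi|^2$. Its eigenvalues are at least $\tau$, so $e^{-iq'(D)}G_\delta$ is a product of one-dimensional Gaussians of modulus at most $(4\pi\tau)^{-1/2}$. Thus $\|G_\delta\|_\E\le(4\pi\tau)^{-\dim Y/2}$.
\end{proof}

Estimates for a subsystem must survive the addition of further particles. For a bounded operator $A$ on $\B(Y)$ we therefore define
$$
\|A\|_\cb=\sup_M\|A\otimes I_M\|_{\B(Y\oplus M)\to\B(Y\oplus M)},
$$
where $M=\{0\}$ is allowed. Here $A\otimes I_M$ is first defined on finite sums of products $f(y)h(w)$, which are dense. The operators with $\|A\|_\cb<\infty$ form a Banach algebra, and $\|A\otimes I_M\|_\cb\le\|A\|_\cb$. By Lemma \ref{norms}(a), translations, modulations, and the $e^{-iq(D)}$ have $\cb$ norm at most one.

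For an admissible $v$, set
$$
[v]=\max_{|\alpha|\le d+1}\ \sup_{t,y}\ \langle y\rangle^{\mu+|\alpha|}|\partial_y^\alpha v|,\qquad \nu=\tfrac12\min(\mu,\tfrac52)>1.
$$

\begin{lemma}\label{decay}
Let $\tau\ge0$.

\emph{(a)} For $\phi\in\B(Y)$ and $\psi\in\Sc(Y)$, $\|\phi\otimes\psi\|_\cb\le\|\phi\|_\B\|\psi\|_\F$.

\emph{(b)} Let $Z\subset Y$ be a subspace and $v\in\Sc(Z)$, extended to $Y$ by orthogonal projection. Then
$$
\|ve^{i\tau\Delta}\|_\cb\le\min\big(\|v\|_\F,\ (4\pi\tau)^{-\dim Z/2}\|v\|_{L^1(Z)}\big).
$$

\emph{(c)} On $Y=X^a$, for $b\subset a$, $v$ admissible, and $\phi,\psi\in C_c^\infty(Y)$,
$$
\|v_b(t)e^{i\tau\Delta}\|_\cb\les[v]\langle\tau\rangle^{-\nu},\qquad \|(\phi\otimes\psi)e^{i\tau\Delta}\|_\cb\les\langle\tau\rangle^{-\nu}.
$$
\end{lemma}

\begin{proof}[Proof of Lemma \ref{decay}]
(a) The extended operator sends $f$ to $\phi(y)h(w)$, where $h=\int\psi(y)f(y,\cdot)\,dy$. Apply both parts of Lemma \ref{norms}(b).

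(b) The first bound holds because $v$ is a superposition of modulations. For the second, write $Y\oplus M=Z\oplus Z'$, with variables $(z,z')$ and dual variables $(\eta,\zeta)$. By transposition, it suffices to estimate $\|e^{-iq(D)}(vg)\|_\infty$ for every $q\ge0$ with $q(\eta,0)\ge\tau|\eta|^2$.

Completing the square gives
$$
q(\eta,\zeta)=q_1(\eta+J\zeta)+q_2(\zeta),
$$
where $q_1=q(\cdot,0)$, $J$ is linear, and the Schur complement $q_2$ is nonnegative. Let $G$ be the convolution kernel of $e^{-iq_1(D)}$ on $Z$. Then $|G|\le(4\pi\tau)^{-\dim Z/2}$. Since $e^{-iq_2(D_{z'})}$ commutes with $v$,
$$
e^{-iq(D)}(vg)(z,z')=\int_ZG(\theta)\,v(z-\theta)\,\big(e^{-iq_2(D_{z'})}g\big)(z-\theta,z'-J^T\theta)\,d\theta.
$$
The last factor is bounded by $\|g\|_\E$, which proves (b).

(c) Split $v$ smoothly into pieces supported where $\langle y\rangle\sim2^j$. By rescaling, the $j$th piece has $\F$ norm $\les2^{-2\nu j}[v]$ and $L^1$ norm $\les2^{(d-2\nu)j}[v]$. Since $2\nu<d$,
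$$
\sum_{j\ge0}2^{-2\nu j}\min\big(1,(4^j/\tau)^{d/2}\big)\les\langle\tau\rangle^{-\nu}.
$$
This gives the first estimate. For the second, write $\phi\otimes\psi=(\phi\otimes\psi)v$ with $v\in C_c^\infty(Y)$, and use (b) with $Z=Y$.
\end{proof}

\subsection{Wiener spaces}
A \emph{kernel} is a strongly measurable family $K(t,s)$, $s\le t$, of operators on $\B(Y)$ whose norms are bounded on each strip $0\le t-s\le\ell$. Kernels act on causal functions, and compose, by
$$
KF(t)=\int_{-\infty}^tK(t,s)F(s)\,ds,\qquad (K_1K_2)(t,s)=\int_s^tK_1(t,r)K_2(r,s)\,dr.
$$
The Neumann series for $(I+K)^{-1}$ converges on every strip. Below, $(I+K)^{-1}$ always denotes this Volterra inverse.

\begin{definition}
The space $\W$ consists of the kernels with
$$
\|K\|_\W=2\sum_{j\ge0}\ \sup_{j\le t-s<j+1}\|K(t,s)\|_\cb<\infty.
$$
The space $\W_0\supset\W$ is defined in the same way, using the operator norm on $\B(Y)$ instead of the $\cb$ norm.
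\end{definition}

Both spaces are Banach algebras, and their elements are bounded on $L^2(\R;\B)$. Multiplying a uniformly bounded kernel by an element of $\W$ or $\W_0$ gives a kernel that is uniformly bounded in the corresponding norm.

We use the theorem of Bochner--Phillips \cite{boph}: if an absolutely convergent Fourier series with coefficients in a unital Banach algebra is invertible at every point, then its inverse has an absolutely convergent Fourier series.

\begin{lemma}\label{wiener}
Let $K\in\W_0$. Suppose that $\|(I+K)^{-1}F\|_{L^2(\R;\B)}\les\|F\|_{L^2(\R;\B)}$ for all causal $F$. Then $(I+K)^{-1}\in I+\W_0$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{wiener}]
Causal functions are dense, so $G=(I+K)^{-1}$ extends to a two-sided inverse on $L^2(\R;\B)$. Let $1_l$ denote multiplication by the indicator of $[l,l+1)$, and let $e_\theta$ denote multiplication by $e^{i\theta\lfloor t\rfloor}$.

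There is a summable sequence $(k_j)_{j\in\Z}$ with $\|K(t,s)\|\le k_{\lfloor t\rfloor-\lfloor s\rfloor}$. Therefore
$$
e_\theta(I+K)e_\theta^{-1}=I+\sum_je^{ij\theta}K_j,\qquad K_j=\sum_l1_{l+j}K1_l,\qquad\|K_j\|\le k_j.
$$
This operator has the inverse $e_\theta Ge_\theta^{-1}$. By the Bochner--Phillips theorem, the norms $g_j$ of the Fourier coefficients of the inverse are summable. Clearly $\|1_{l+j}G1_l\|\le g_j$.

Now use $G=I-K+KGK$. For $f\in\B$, the value $(KGK)(t,s)f$ is obtained by applying $KG$ to the function $K(\cdot,s)f$ and evaluating at $t$. Its norm is at most $(k*g*k)_{\lfloor t\rfloor-\lfloor s\rfloor}\|f\|_\B$. Hence $KGK\in\W_0$.
\end{proof}

\subsection{Regular Hamiltonians}
Fix a cluster $a$ and put $Y=X^a$. When no confusion can arise, we omit $a$ from $V^a$, $H^a$, and $U^a$. Let
$$
\Gamma(t,s)=e^{i(t-s)\Delta},\qquad L=I+iV\Gamma.
$$
Lemma \ref{decay}(c) gives $V\Gamma\in\W$. Duhamel's formula gives
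\begin{equation}\label{duhamel}
U=\Gamma L^{-1},\qquad L^{-1}=I-iVU.
\end{equation}
The Dyson series for $U$ converges on strips in the $\cb$ norm. It also converges in every space defined by finitely many norms $\|x^\alpha\partial^\gamma f\|_2$, so $U(t,s)$ preserves $\Sc$. The same is true after adding to $V$ a finite-rank operator built from $C_c^\infty$ functions.

We shall need the form of the terms in this series. Write $V_b(s)=\int_{X^b}\widetilde V_b(s,\xi)e^{i\xi\cdot x}\,d\xi$. Since
$$
\Gamma(t,s)e^{i\xi\cdot x}=e^{i\xi\cdot(x-2(t-s)D)}\Gamma(t,s),
$$
for $t\ge s_1\ge\dots\ge s_k\ge s$ we have
\begin{multline}\label{word}
\Gamma(t,s_1)V_{b_1}(s_1)\Gamma(s_1,s_2)\cdots V_{b_k}(s_k)\Gamma(s_k,s)\\
=\int\prod_{j}\widetilde V_{b_j}(s_j,\xi_j)\,e^{i\varphi(\xi)}\,e^{i(\Lambda_1\xi\cdot x+\Lambda_2\xi\cdot D)}\,d\xi\ \Gamma(t,s).
\end{multline}
Here
$$
\Lambda_1\xi=\sum_j\xi_j,\qquad\Lambda_2\xi=-2\sum_j(t-s_j)\xi_j,
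$$
and $\varphi$ is a real quadratic form with coefficients $O(t-s)$.

\begin{definition}
The cluster $a$ is \emph{regular} if $L^{-1}\in I+\W$. The potential $V$ is \emph{regular} if every cluster is regular both for $V(t)$ and for $V(-t)$.
\end{definition}

By \eqref{duhamel}, regularity of $a$ is equivalent to $VU\in\W$. It implies that $\sup_{s\le t}\|U(t,s)\|_\cb<\infty$, and that $v_bU\in\W$ for every admissible $v$ and $b\subset a$.

The invertible elements of a Banach algebra form an open set. By Lemma \ref{decay}(c), \emph{regularity therefore persists under perturbations $W$ with $\max_{ij}[W_{ij}]$ sufficiently small.}

To control derivatives, let
$$
\|f\|_{r,\xi}=\sum_{|\alpha|\le r}\|(D-\xi)^\alpha f\|_\B,\qquad\xi\in Y.
$$
By Lemma \ref{norms}(a), uniformly in $\xi$,
\begin{equation}\label{embed}
\|e^{i\xi\cdot x}f\|_{r,\xi}=\|f\|_{r,0},\qquad\|\langle D-\xi\rangle^rf\|_2\les\|f\|_{r+n,\xi}.
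\end{equation}

\begin{lemma}\label{derivatives}
Let $Q$ be the orthogonal projection onto a finite-dimensional subspace of $C_c^\infty(Y)$, possibly $\{0\}$. Let $U_\sharp$ be the forward propagator of $H-iQ$, and assume that $(L+Q\Gamma)^{-1}\in I+\W_0$.

Then for each $r$, each admissible $v$, and each $b\subset a$, there is a summable sequence $(k_j)$ such that
$$
\|U_\sharp(t,s)f\|_{r,\xi}\les\|f\|_{r,\xi},\qquad\|v_b(t)U_\sharp(t,s)f\|_{r,\xi}\le k_{\lfloor t-s\rfloor}\|f\|_{r,\xi},
$$
for $s\le t$ and uniformly in $\xi$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{derivatives}]
Put $V_\sharp=V-iQ$, and let $\ad^\gamma$ denote iterated commutators with the components of $D$. Since $U_\sharp=\Gamma(L+Q\Gamma)^{-1}$, this kernel is uniformly bounded on $\B$. By Lemma \ref{decay}(c), all the kernels $\ad^\gamma(V_\sharp)U_\sharp$ and $\ad^\gamma(v_b)U_\sharp$ belong to $\W_0$.

Iterating $[D_j,U_\sharp]=-iU_\sharp[D_j,V_\sharp]U_\sharp$ shows that $\ad^\gamma(U_\sharp)$ is uniformly bounded and that $\ad^\gamma(v_bU_\sharp)\in\W_0$. The conclusion follows from the identity
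\begin{equation}\label{leibniz}
(D-\xi)^\alpha A=\sum_{\gamma\le\alpha}\binom\alpha\gamma\ad^\gamma(A)(D-\xi)^{\alpha-\gamma}.\qedhere
\end{equation}
\end{proof}

\begin{proposition}\label{consequences}
If $V$ is admissible and regular, then every $H^a$ is ionizing.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{consequences}]
The forward propagator of the potential $V(-t)$ is the complex conjugate of $U(-t,-s)$. It therefore suffices to consider $t\ge s$.

Property 3 follows from Lemma \ref{derivatives}, with $Q=0$, and \eqref{embed}. The same lemma, applied to $V$ and to the zero potential, gives
$$
\int_s^\infty\big(\|V(t)U(t,s)f\|_2+\|V(t)\Gamma(t,s)f\|_2\big)\,dt<\infty,\qquad f\in\Sc.
$$
By Cook's argument, both $U(s,t)\Gamma(t,s)$ and its inverse converge strongly as $t\to\infty$. The two limits are mutually inverse isometries. This is Property 1.

For Property 2, let $n_a=\dim X^a$ and
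$$
\omega(\tau)=\sup\{\|U(t,s)f\|_\E:\ t-s=\tau,\ f\in\Sc,\ \|f\|_\B\le1\}.
$$
By \eqref{word} and Lemma \ref{norms}, $\omega(\tau)\les\tau^{-n_a/2}e^{C\tau}$. Since $U$ is uniformly bounded on $\B$, the function $\omega$ is bounded on $[1,\infty)$. The transpose of $U(t,s)$ is a forward propagator for $V(-t)$. Hence $U(t,s)$ is also uniformly bounded in the $\E$ norm.

Duhamel's formula gives
$$
U(s+2\tau,s)=e^{i\tau\Delta}U(s+\tau,s)+R_\tau,
$$
where
$$
\|R_\tau\|_\cb\le\delta(\tau):=\int_\tau^\infty\sup_{r}\|V(r+\sigma)U(r+\sigma,r)\|_\cb\,d\sigma.
$$
The integrand is dominated by an integrable step function, which we use in its place. Thus $\delta(\tau)\to0$ as $\tau\to\infty$.

Multiply on the left by $U(s+4\tau,s+2\tau)$ and apply Lemma \ref{norms}(c) to the first term. We obtain
$$
\omega(4\tau)\le C\tau^{-n_a/2}+\delta(\tau)\,\omega(2\tau).
$$
For large $\tau$ we have $2^{n_a/2}\delta(\tau)\le1/2$. Induction over dyadic intervals then shows that $\tau^{n_a/2}\omega(\tau)$ is bounded. Finally, $\|\cdot\|_\infty\le\|\cdot\|_\E$ and $\|\cdot\|_\B\le\|\cdot\|_1$.
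\end{proof}

\subsection{Hamiltonians with regular subsystems}
Throughout this subsection, $V$ is localized and \emph{all clusters strictly contained in $a$ are regular}. The second assumption is empty when $a$ is a pair. We show that the obstruction to the regularity of $a$ has finite rank in the space variables.

Call a kernel \emph{elementary} if it is a finite sum of terms $f(t,s)\,\phi\otimes\psi$, where $\phi,\psi\in C_c^\infty(Y)$ and $f$ is a bounded Borel function supported in a strip.

\begin{lemma}\label{compact}
There are $P\in I+\W$ and an integer $p$ with the following property. If $E=I-LP$ and $E'=I-PL$, then $E^p$ and $(E')^pV_b$, for $b\subset a$, are limits in $\W$ of elementary kernels.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{compact}]
Let $\mathcal Z$ be the set of subspaces $Z\ne Y$ that are sums of spaces $X^b$ with $b\subset a$. We include $Z=\{0\}$. For $Z\in\mathcal Z$ put
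$$
V_Z=\sum_{X^b\subset Z}V_b,\qquad L_Z=I+iV_Z\Gamma.
$$
The space $Z$ is the orthogonal sum of spaces $X^{a_l}$, with $a_l\subsetneq a$ disjoint. The propagator $U_Z$ of $-\Delta+V_Z$ is the product of the commuting operators $U^{a_l}\otimes I$ and the free flow on $Y\ominus Z$. Each factor is uniformly bounded in the $\cb$ norm, and $V^{a_l}U^{a_l}\in\W$. Therefore
$$
L_Z^{-1}=I-iV_ZU_Z\in I+\W.
$$

By downward recursion, choose integers $c_Z$ such that $\sum_{Z\supset Z'}c_Z=1$ for every $Z'\in\mathcal Z$. Set
$$
P=\sum_{Z\in\mathcal Z}c_ZL_Z^{-1}.
$$
Taking $Z'=\{0\}$ shows that $P\in I+\W$. Hence $E,E'\in\W$.

Expand all inverses in \emph{words} $(V_{b_1}\Gamma)\cdots(V_{b_k}\Gamma)$. A word of length $k$ has $\cb$ norm at most $C^k(t-s)^{k-1}/(k-1)!$, so the expansions converge absolutely and uniformly on strips.

Call a word \emph{spanning} if $X^{b_1}+\dots+X^{b_k}=Y$. By the choice of $c_Z$, a word that is not spanning has the same coefficient in $P$ as in $L^{-1}$. Thus
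$$
E=L(L^{-1}-P)\qquad\text{and}\qquad E'=(L^{-1}-P)L
$$
contain only spanning words.

Let $p$ exceed the number of pairs in $a$. Every word in $E^p$ or $(E')^p$ is a concatenation of $p$ spanning words. At least one of these contains no letter that occurs only once in the whole word. Consequently, \emph{the letters that occur at least twice already span $Y$.}

Fix such a word and a strip $t-s\le\ell$. The word is the integral of \eqref{word}, with $s_1=t$, over $s_2,\dots,s_k$. Discard the region in which two of the times $s_j$ are within $\delta$ of each other. The resulting error tends to zero with $\delta$, uniformly on the strip and in the $\cb$ norm.

If a letter $b$ occurs at two different times, then the range of
$$
\Lambda=(\Lambda_1,\Lambda_2):\ X^{b_1}\times\dots\times X^{b_k}\to Y\times Y
$$
contains $X^b\times X^b$. On the remaining region, therefore, $\Lambda$ ranges over a compact set of surjective linear maps.

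Since $V$ is localized, the density in \eqref{word} lies in a bounded set of Schwartz functions. Integrating it along the fibers of $\Lambda$ turns \eqref{word} into
$$
\int_{Y\times Y}A(\eta,z)e^{i(\eta\cdot x+z\cdot D)}\,d\eta\,dz\ \Gamma(t,s),
$$
with $A$ in a bounded subset of $\Sc(Y\times Y)$. The integral kernels of these operators also form a bounded subset of $\Sc(Y\times Y)$. This remains true after integration in the times $s_j$ and after multiplication on the right by $V_b(s)$.

By Lemma \ref{decay}(a), the Hermite expansions of the integral kernels in such a set converge uniformly in the $\cb$ norm. Their coefficients are bounded Borel functions of $(t,s)$. Each Hermite function can in turn be approximated in $\Sc$ by $C_c^\infty$ functions.

Thus $E^p$ and $(E')^pV_b$ are uniform limits of elementary kernels on each strip. They belong to $\W$, so their parts outside a wide strip have small $\W$ norm.
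\end{proof}

\begin{lemma}\label{parametrix}
There are an orthogonal projection $Q$ onto a finite-dimensional subspace of $C_c^\infty(Y)$, operators $A,A'\in I+\W$, and kernels $B,B'\in\W$ such that
\begin{equation}\label{leftright}
L^{-1}=A+BQU,\qquad LA'=I-QB'.
\end{equation}
Moreover:

\emph{(a)} if $L^{-1}\in I+\W_0$, then $a$ is regular;

\emph{(b)} without any further assumption, $(L+Q\Gamma)^{-1}\in I+\W_0$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{parametrix}]
Write $E^p=F+S$, with $F$ elementary and $\|S\|_\W<1$. Put
$$
A'=P\sum_{j<p}E^j\,(I-S)^{-1},\qquad B'=F(I-S)^{-1}.
$$
Then $LA'=I-B'$.

Next let $P'=\sum_{j<p}(E')^jP$, so that $L^{-1}=P'+(E')^pL^{-1}$. Choose $v\in C_c^\infty(\R^d)$ with $V_bv_b=V_b$ for all $b$. By \eqref{duhamel},
$$
L^{-1}=P'+(E')^p-i\sum_b(E')^pV_b\,v_bU.
$$
Write $-i(E')^pV_b=F_b+S_b$, where $F_b$ is elementary and $S_b$ is so small that $S'=\sum_bS_bv_b\Gamma$ has $\W$ norm less than one. Since $U=\Gamma L^{-1}$, we obtain $L^{-1}=A+BU$ with
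$$
A=(I-S')^{-1}\big(P'+(E')^p\big),\qquad B=(I-S')^{-1}\sum_bF_bv_b.
$$
Let $Q$ project onto the span of the real and imaginary parts of the finitely many functions of $x$ that occur in $F$ and in the $F_bv_b$. Then $B=BQ$ and $B'=QB'$, which proves \eqref{leftright}.

(a) We have $L^{-1}=A'+L^{-1}QB'$. If $K\in\W_0$, then $KQ\in\W$ by Lemma \ref{decay}(a). Hence $L^{-1}\in I+\W$.

(b) Let $L_\sharp=L+Q\Gamma$, and let $g\in L^2(\R;\Ran Q)$ be causal. Put $w=L_\sharp^{-1}g$ and $u=\Gamma w$. Then $\partial_tu=-iHu-Qu+g$, so
$$
\tfrac12\|u(t)\|_2^2+\int_{-\infty}^t\|Qu\|_2^2=\Rea\int_{-\infty}^t\langle g,Qu\rangle.
$$
It follows that $\|Qu\|_{L^2_{t,x}}\le\|g\|_{L^2_{t,x}}$. Since $Lw=g-Qu$, the first identity in \eqref{leftright} gives
$$
w=A(g-Qu)+BQu.
$$
Therefore $L_\sharp^{-1}Q$ is bounded on causal functions in $L^2(\R;\B)$.

The second identity in \eqref{leftright} gives $L_\sharp A'=I-Q(B'-Q\Gamma A')$, that is,
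$$
L_\sharp^{-1}=A'+L_\sharp^{-1}Q(B'-Q\Gamma A').
$$
So $L_\sharp^{-1}$ is bounded as well, and Lemma \ref{wiener} applies.
\end{proof}

From now on $Q$ is this projection, $H_\sharp=H-iQ$, and $U_\sharp$ is the forward propagator of $H_\sharp$. It is a contraction on $L^2$, and Lemma \ref{derivatives} applies to it. We record two further estimates.

For a function $F(t)$ with values in $\Sc(Y)$, let
$$
\|F\|_{\inn,r,\xi}^2=\sum_{j\in\Z}\Big(\int_j^{j+1}\|F(t)\|_{r,\xi}\,dt\Big)^2,\qquad
\|F\|_{\out,r,\xi}^2=\sum_{j\in\Z}\ \sup_{j\le t<j+1}\|F(t)\|_{r,\xi}^2.
$$

\begin{lemma}\label{smoothing}
Let $F$ be causal and supported in a fixed tube, and let $u=U_\sharp F$. For $v\in C_c^\infty(\R^d)$ and $b\subset a$,
$$
\|v_bu\|_{\out,r,\xi}\les\|F\|_{\inn,r,\xi},\qquad\sup_t\|\langle D-\xi\rangle^ru(t)\|_2\les\|F\|_{\inn,r+n,\xi}.
$$
The constants are independent of $\xi$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{smoothing}]
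The first estimate is Lemma \ref{derivatives} combined with Young's inequality.

For the second, let $u^\alpha=(D-\xi)^\alpha u$ with $|\alpha|\le r$. By \eqref{leibniz}, $\partial_tu^\alpha=-iH_\sharp u^\alpha+F^\alpha$, where
$$
F^\alpha=(D-\xi)^\alpha F-i\sum_{0<\gamma\le\alpha}\binom\alpha\gamma\ad^\gamma(V-iQ)\,u^{\alpha-\gamma}.
$$
Every term of $F^\alpha$ is supported in a fixed tube. Each commutator term involves only the values of $u$ near that tube. Take $v=1$ on a sufficiently large ball and put $z(t)=\sum_b\|v_bu(t)\|_{r+n,\xi}$. Since $Q\ge0$, \eqref{embed} gives
$$
\partial_t\|u^\alpha\|_2^2\le2|\langle F^\alpha,u^\alpha\rangle|\les\big(\|F(t)\|_{r+n,\xi}+z(t)\big)z(t).
$$Integrate in time and use the first estimate.
\end{proof}

\begin{lemma}\label{escape}
Let $\xi\in X^b$ and let $g\in\Sc$ be supported in $\{|x^b|\le R\}$. If $t-s\le\ell$ and $|\xi|(t-s)\ge R$, then
$$
\|U_\sharp(t,s)(e^{i\xi\cdot x}g)\|_{L^2(|x^b|\le R)}\le\frac{C_{\ell,R}}{|\xi|(t-s)}\|g\|_{H^1}.
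$$
\end{lemma}

\begin{proof}[Proof of Lemma \ref{escape}]
Let $\phi(t)=U_\sharp(t,s)(e^{i\xi\cdot x}g)$, and let $D^b$ be the $X^b$ component of $D$. The operators $D^b-\xi$ and $x^b-2(t-s)D^b$ commute with $\partial_t-i\Delta$. For $t-s\le\ell$, their commutators with $V-iQ$ are bounded on $L^2$, independently of $\xi$.

By Duhamel's formula, each of these operators maps $\phi(t)$ to a function of $L^2$ norm at most $C_{\ell,R}\|g\|_{H^1}$. The same is then true of $x^b-2(t-s)\xi$. Where $|x^b|\le R$, this vector has length at least $|\xi|(t-s)$.
\end{proof}

\subsection{Removing the obstruction}
We now perturb $V$ by a periodic train of weak, short, rapidly oscillating pulses. Each pulse transfers a little mass from the interaction region to high momentum. Since the total mass is conserved, the solution cannot stay in that region for long.

Fix $\rho\in C_c^\infty(0,1)$ with $\rho\ge0$ and $\int\rho=1$, and fix a unit vector $e\in\R^d$. For $h>0$ and an even real function $\chi\in C_c^\infty(\R^d)$, define
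\begin{equation}\label{W}
W^\lambda_{ij}(t,y)=2\rho_\lambda(t)\chi(y)\cos(\lambda e\cdot y),\qquad\rho_\lambda(t)=\sum_{l\in\Z}\lambda^3\rho\big(\lambda^3(t-lh)\big).
\end{equation}

\begin{proposition}\label{golden}
Let $V$ be localized and let $T>0$. Assume that all clusters strictly contained in $a$ are regular. There exist $\chi$ and $h$, with $T/h\in\mathbb N$, such that the following holds. For every integer $\kappa>2n+4$ and all sufficiently large $\lambda$, the cluster $a$ is regular for $V+\lambda^{-\kappa}W^\lambda$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{golden}]
Choose $\chi$ so that every $\chi_b$, $b\subset a$, equals one near the supports of the functions in $\Ran Q$. The number $h$ will be fixed in Step 2. Put $\epsilon=\lambda^{-\kappa}$ and $W=\sum_{b\subset a}W_b^\lambda$. Implicit constants and $o(1)$ terms may depend on $V$, $\chi$, $h$, and $\kappa$; the constants do not depend on $\lambda$, and $o(1)$ refers to $\lambda\to\infty$.

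\smallskip
\emph{Step 1: reduction to the finite-dimensional block.}
Let $L_\epsilon=L+i\epsilon W\Gamma$ and $U_\epsilon=\Gamma L_\epsilon^{-1}$. We have $[\epsilon W_{ij}^\lambda]\les\lambda^{d+4-\kappa}\to0$. For large $\lambda$, the smaller clusters therefore remain regular. By Lemma \ref{parametrix}(b), we also have
$$
G:=(L_\epsilon+Q\Gamma)^{-1}\in I+\W_0.
$$
Two applications of the resolvent identity give the Feshbach formula
$$
L_\epsilon^{-1}=G+GQ\Gamma G+G\,(QU_\epsilon Q)\,Q\Gamma G.
$$
By Lemma \ref{wiener}, and Lemma \ref{parametrix}(a) applied to the perturbed potential, it suffices to show that $QU_\epsilon Q$ is bounded on causal functions in $L^2(\R;\Ran Q)$.

Let $g$ be such a function and let $u=U_\epsilon g$. Fix $t_1\in h\Z$. All norms in time are now taken over $t\le t_1$, and $\|\cdot\|$ denotes the $L^2_{t,x}$ norm on this half-line. By causality, Lemma \ref{smoothing} applies to these truncated norms. All of them are finite, and no estimate will depend on $t_1$.

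Since $H+\epsilon W$ is self-adjoint,
\begin{equation}\label{mass}
\|u(t_1)\|_2^2=2\Rea\int_{-\infty}^{t_1}\langle g,u\rangle\,dt\le2\|g\|\,\|Qu\|.
\end{equation}
Put $\beta=g+Qu$, so that
$$
\partial_tu=-iH_\sharp u+\beta-i\epsilon Wu.
$$
We shall prove that, for large $\lambda$,
\begin{equation}\label{observe}
\|Qu\|\le C\epsilon^{-1}\|u(t_1)\|_2+\tfrac12\|\beta\|.
\end{equation}
Together with \eqref{mass}, this gives $\|Qu\|\les\epsilon^{-2}\|g\|$. Letting $t_1\to\infty$ then proves the proposition.

\smallskip
\emph{Step 2: the leading term.}
Let $u_0=U_\sharp\beta$. Because $\beta$ takes values in $\Ran Q$, Lemma \ref{smoothing} gives
\begin{equation}\label{u0}
\|v_bu_0\|_{\out,r,0}+\|u_0(t_1)\|_{H^r}\les\|\beta\|
\end{equation}
for every $r$, every $v\in C_c^\infty$, and every $b\subset a$. The constants here do not depend on $h$.

Fix one pair $b\subset a$ and put $\phi=\chi_bu_0$. Then $Qu_0=Q\phi$. From $\partial_tQu_0=-iQH_\sharp u_0+\beta$ we get $\|\partial_tQu_0\|\le C_0\|\beta\|$, with $C_0$ independent of $h$. Choose $h$ so that $\sqrt2\,hC_0\le1/4$ and $T/h\in\mathbb N$.

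The elementary inequality
$$
\int_0^h|f|^2\le2h|f(0)|^2+2h^2\int_0^h|f'|^2
$$
now yields
\begin{equation}\label{sample}
\|Qu_0\|\le\sqrt{2h}\,\Big(\sum_{lh<t_1}\|\phi(lh)\|_2^2\Big)^{1/2}+\tfrac14\|\beta\|.
\end{equation}

\smallskip
\emph{Step 3: the first correction.}
For each pair $b'\subset a$, write $e\cdot y_{b'}=\eta_{b'}\cdot x$ with $0\ne\eta_{b'}\in X^{b'}$. Let $\Xi$ be the set of the vectors $\pm\lambda\eta_{b'}$. Distinct points of $\Xi\cup\{0\}$ are at distance at least $2c\lambda$, for some $c>0$. For $\xi=\pm\lambda\eta_{b'}$ set
$$
u_\xi=U_\sharp F_\xi,\qquad F_\xi=-i\rho_\lambda e^{i\xi\cdot x}\chi_{b'}u_0.
$$
Then
$$
u=u_0+\epsilon\sum_{\xi\in\Xi}u_\xi+u_2,\qquad u_2=-i\epsilon U_\sharp W(u-u_0).
$$

The integral of $\rho_\lambda$ over unit intervals is bounded uniformly in $\lambda$. By \eqref{embed} and \eqref{u0}, $\|F_\xi\|_{\inn,r,\xi}\les\|\beta\|$ for every $r$. Hence Lemma \ref{smoothing} gives
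\begin{equation}\label{uxi}
\|\chi_bu_\xi\|_{\out,n+1,\xi}+\|\langle D-\xi\rangle u_\xi(t_1)\|_2\les\|\beta\|.
\end{equation}

To estimate $u_2$, let $\mathcal N(f)=\sum_{b'}\|\chi_{b'}f\|_{\out,n,0}$. Each $W^\lambda_{b'}f$ is supported in a fixed tube and satisfies $\|W^\lambda_{b'}f\|_{\inn,n,0}\les\lambda^n\mathcal N(f)$. Since $u-u_0=-i\epsilon U_\sharp Wu$, Lemma \ref{smoothing} gives
$$
\mathcal N(u-u_0)\les\epsilon\lambda^n\big(\mathcal N(u-u_0)+\|\beta\|\big).
$$
For large $\lambda$ the first term on the right can be absorbed. It follows that
\begin{equation}\label{u2}
\|Q(u-u_0)\|\les\epsilon\lambda^n\|\beta\|,\qquad\|u_2(t_1)\|_2\les\epsilon^2\lambda^{2n}\|\beta\|.
\end{equation}

Now fix $\xi=\lambda\eta_b$, and let $\Pi$ be the Fourier projection onto the ball of radius $c\lambda$ about $\xi$. By \eqref{u0} with $r=\kappa+1$,
$$
\|\Pi u_0(t_1)\|_2\les\epsilon\lambda^{-1}\|\beta\|.
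$$
By \eqref{uxi}, the functions $(1-\Pi)u_\xi(t_1)$ and $\Pi u_{\xi'}(t_1)$, $\xi'\ne\xi$, have $L^2$ norm $\les\lambda^{-1}\|\beta\|$. Also $\epsilon\lambda^{2n}\le\lambda^{-1}$. Applying $\Pi$ to the expansion of $u(t_1)$, we conclude that
\begin{equation}\label{upper}
\|u_\xi(t_1)\|_2\le\epsilon^{-1}\|u(t_1)\|_2+C\lambda^{-1}\|\beta\|.
\end{equation}

\smallskip
\emph{Step 4: the pulses add up incoherently.}
We claim that
\begin{equation}\label{lower}
\|u_\xi(t_1)\|_2^2=\sum_{lh<t_1}\|\phi(lh)\|_2^2+o(1)\|\beta\|^2.
\end{equation}
The mass identity for $u_\xi$ reads
$$
\|u_\xi(t_1)\|_2^2=2\Rea\iint_{s<t<t_1}\rho_\lambda(t)\rho_\lambda(s)\,\Phi(t,s)\,ds\,dt-2\|Qu_\xi\|^2,
$$
where
$$
\Phi(t,s)=\big\langle e^{i\xi\cdot x}\phi(t),\ U_\sharp(t,s)e^{i\xi\cdot x}\phi(s)\big\rangle.
$$
For $\psi\in\Ran Q$ we have $\|\langle D-\xi\rangle^{-1}\psi\|_2\les\lambda^{-1}\|\psi\|_2$. So \eqref{embed} and \eqref{uxi} give $\|Qu_\xi\|\les\lambda^{-1}\|\beta\|$.

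Let $I_l=[lh,lh+\lambda^{-3}]$, for $lh<t_1$. Take $v\in C_c^\infty(\R^d)$ equal to one near the support of $\chi$, and set
$$
d_l=\sup_{t\in I_l}\|v_bu_0(t)\|_{n+2,0}+\|\beta\|_{L^2(I_l\times Y)}.
$$
By \eqref{u0}, $\sum_ld_l^2\les\|\beta\|^2$.

Suppose first that $s<t$ lie in the same interval $I_l$. The equation for $u_0$ gives
$$
\|\phi(t)-\phi(lh)\|_2\les\lambda^{-3/2}d_l,
$$
and likewise for $s$. Since $U_\sharp$ is a contraction on $L^2$,
$$
\|(U_\sharp(t,s)-I)e^{i\xi\cdot x}\phi(s)\|_2\le\int_s^t\|H_\sharp(r)e^{i\xi\cdot x}\phi(s)\|_2\,dr\les\lambda^{-3}\lambda^2d_l.
$$
Thus $\Phi(t,s)=\|\phi(lh)\|_2^2+O(\lambda^{-1}d_l^2)$. The weight $2\rho_\lambda(t)\rho_\lambda(s)$ has integral one over $\{s<t\}\cap I_l^2$. These terms therefore produce the sum in \eqref{lower}, up to $O(\lambda^{-1})\|\beta\|^2$.

Suppose next that $s\in I_{l'}$ and $t\in I_l$ with $l'<l$. Then $t-s\ge h/2$ for large $\lambda$. Lemma \ref{derivatives} and \eqref{embed} give
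$$
|\Phi(t,s)|\les k_{\lfloor t-s\rfloor}\,d_ld_{l'},
$$
where $(k_j)$ is summable and independent of $\lambda$. If $t-s\le\ell$, Lemma \ref{escape} gives instead
$$
|\Phi(t,s)|\le C_\ell\lambda^{-1}d_ld_{l'}.
$$
By Schur's test, these terms contribute at most
$$
\Big(C'_\ell\lambda^{-1}+C\sum_{j\ge\ell-1}k_j\Big)\|\beta\|^2.
$$
Taking first $\ell$ and then $\lambda$ large proves \eqref{lower}.

Finally, \eqref{sample}, \eqref{u2}, \eqref{upper}, and \eqref{lower} combine to give
$$
\|Qu\|\le\sqrt{2h}\,\epsilon^{-1}\|u(t_1)\|_2+\big(\tfrac14+o(1)\big)\|\beta\|.
$$
This implies \eqref{observe}.
\end{proof}

\subsection{Generic Hamiltonians}
It remains to treat all the clusters at once.

\begin{proposition}\label{pulses}
Let $V$ be localized, let $T>0$, and let $\mathcal O$ be a neighborhood of zero in $\V$. There is a localized $W\in\mathcal O\cap\V_T$, all of whose components equal one even function of $y$, such that $V+W$ is regular.
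\end{proposition}

\begin{proof}[Proof of Proposition \ref{pulses}]
The functions in \eqref{W} have a fixed support in $y$, and $\partial_t^k\partial_y^\alpha W^\lambda_{ij}=O(\lambda^{3+3k+|\alpha|})$. If $\kappa$ is large, then $\lambda^{-\kappa}W^\lambda\to0$ in any prescribed finite set of seminorms of $\V$. So the perturbation in Proposition \ref{golden} can be placed in any neighborhood of zero.

List the clusters in order of nondecreasing size, each one twice, once for each direction of time. Go through the list, applying Proposition \ref{golden} to the current potential or to its time reversal. At each step, choose the perturbation so small that all the regularity already obtained persists. The hypothesis of Proposition \ref{golden} then holds at the next step.

The list is finite, so the sum of the perturbations can be kept in $\mathcal O$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
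Let $\mathcal G$ be the set of regular potentials in $\V$. It is open, because the $[V_{ij}]$ are continuous seminorms on $\V$. By Proposition \ref{consequences}, its elements give ionizing Hamiltonians for all subsystems.

Multiplying by radial cutoffs in $y$ shows that the localized potentials are dense in $\V$. These cutoffs preserve periodicity, evenness, and equality of the components. The perturbations in Proposition \ref{pulses} preserve the same properties, so that proposition gives all the density statements.
\end{proof}

\begin{proof}[Proof of Theorem \ref{universal}]
Let $\mathcal C$ be the class of potentials in the statement. Give it the separable metrizable topology of $L^1_{\mathrm{loc}}(\R;\F)$, componentwise. Choose a dense sequence $V^{(m)}\in\mathcal C$ in which every term occurs infinitely often.

Translate the restrictions of $V^{(m)}$ to $[-mT,mT]$ by multiples of $T$, so that they occupy disjoint intervals. Let $V^\infty$ equal these translates on those intervals and zero elsewhere. Then $V^\infty\in\mathcal C$. Proposition \ref{pulses} requires no regularity in time, so it gives a localized $W\in\mathcal O\cap\V_T$ for which $V^\infty+W$ is regular.

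Let $v\in C_c^\infty(\R^d)$ equal one on the ball of radius $R$ and on the spatial support of $W$. For every cluster $a$ and every $b\subset a$, the propagator of $V^\infty+W$ satisfies
\begin{equation}\label{uniform}
\|v_bU^a(t,s)\|_\cb\le k_{\lfloor t-s\rfloor},\qquad\sum_jk_j<\infty.
\end{equation}

The operator $U^a(t,s)$ depends only on the potential during $[s,t]$, and $W$ has period $T$. Hence \eqref{uniform} holds for each $V^{(m)}+W$, for all $s\le t$ and with the same $k_j$. By the Dyson series, $U^a(t,s)$ depends continuously, in the $\cb$ norm, on the potential in $L^1([s,t];\F)$. So \eqref{uniform} holds for $V+W$, for every $V\in\mathcal C$.

Since $(V+W)_b=(V+W)_bv_b$, it follows that $(V+W)^aU^a\in\W$. The same argument applies with time reversed. Thus $V+W$ is regular, and Proposition \ref{consequences} completes the proof.
\end{proof}

\section*{Acknowledgments}
The combination of Wiener inversion with a finite-dimensional Feshbach reduction, on which the proof rests, was learned from \cite{bec}.

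\begin{thebibliography}{CCLR}

\bibitem[Bas]{bas} A.~G.~Baskakov, \emph{Wiener's theorem and asymptotic estimates for elements of inverse matrices}, Funct. Anal. Appl. 24 (1990), pp.~222--224.

\bibitem[Bec1]{bec0} M.~Beceanu, \emph{New estimates for a time-dependent Schr\"odinger equation}, Duke Math. J. 159 (2011), pp.~417--477.

\bibitem[Bec2]{bec} M.~Beceanu, \emph{Dispersive estimates in $\R^3$ with threshold eigenstates and resonances}, Anal. PDE 9 (2016), pp.~813--858.

\bibitem[BeGo]{bego} M.~Beceanu, M.~Goldberg, \emph{Schr\"odinger dispersive estimates for a scaling-critical class of potentials}, Comm. Math. Phys. 314 (2012), pp.~471--481.

\bibitem[BoPh]{boph} S.~Bochner, R.~S.~Phillips, \emph{Absolutely convergent Fourier expansions for non-commutative normed rings}, Ann. of Math. 43 (1942), pp.~409--418.

\bibitem[Bou]{bou} J.~Bourgain, \emph{On long-time behaviour of solutions of linear Schr\"odinger equations with smooth time-dependent potential}, Geometric Aspects of Functional Analysis, Lecture Notes in Math. 1807, Springer, 2003, pp.~99--113.

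\bibitem[CCLR]{cclr} O.~Costin, R.~D.~Costin, J.~L.~Lebowitz, A.~Rokhlenko, \emph{Evolution of a model quantum system under time periodic forcing: conditions for complete ionization}, Comm. Math. Phys. 221 (2001), pp.~1--26.

\bibitem[EnWe]{enwe} V.~Enss, R.~Weder, \emph{The geometrical approach to multidimensional inverse scattering}, J. Math. Phys. 36 (1995), pp.~3902--3921.

\bibitem[GKW]{gkw} I.~Gohberg, M.~A.~Kaashoek, H.~J.~Woerdeman, \emph{The band method for positive and strictly contractive extension problems: an alternative version and new applications}, Integral Equations Operator Theory 12 (1989), pp.~343--382.

\bibitem[Gol]{gol} M.~Goldberg, \emph{Strichartz estimates for the Schr\"odinger equation with time-periodic $L^{n/2}$ potentials}, J. Funct. Anal. 256 (2009), pp.~718--746.

\bibitem[Gra]{graf} G.~M.~Graf, \emph{Asymptotic completeness for $N$-body short-range quantum systems: a new proof}, Comm. Math. Phys. 132 (1990), pp.~73--101.

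\bibitem[Hag]{hag} G.~A.~Hagedorn, \emph{Asymptotic completeness for classes of two, three, and four particle Schr\"odinger operators}, Trans. Amer. Math. Soc. 258 (1980), pp.~1--75.

\bibitem[Hon]{hong} Y.~Hong, \emph{Strichartz estimates for $N$-body Schr\"odinger operators with small potential interactions}, Discrete Contin. Dyn. Syst. 37 (2017), pp.~5355--5365.

\bibitem[How]{how} J.~S.~Howland, \emph{Scattering theory for Hamiltonians periodic in time}, Indiana Univ. Math. J. 28 (1979), pp.~471--494.

\bibitem[IoOC]{iooc} R.~J.~Iorio, M.~O'Carroll, \emph{Asymptotic completeness for multi-particle Schroedinger Hamiltonians with weak potentials}, Comm. Math. Phys. 27 (1972), pp.~137--145.

\bibitem[JSS]{jss} J.-L.~Journ\'e, A.~Soffer, C.~D.~Sogge, \emph{Decay estimates for Schr\"odinger operators}, Comm. Pure Appl. Math. 44 (1991), pp.~573--604.

\bibitem[KeTa]{keta} M.~Keel, T.~Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998), pp.~955--980.

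\bibitem[KiWe]{kiwe} E.~Kirr, M.~I.~Weinstein, \emph{Diffusion of power in randomly perturbed Hamiltonian partial differential equations}, Comm. Math. Phys. 255 (2005), pp.~293--328.

\bibitem[Kor]{kor} E.~L.~Korotyaev, \emph{Scattering theory for a three-particle system with two-body interactions periodic in time}, Theoret. and Math. Phys. 62 (1985), pp.~163--171.

\bibitem[Kur]{kur} V.~G.~Kurbatov, \emph{Algebras of difference and integral operators}, Funct. Anal. Appl. 24 (1990), pp.~156--158.

\bibitem[Lav]{lav} R.~Lavine, \emph{Commutators and scattering theory I. Repulsive interactions}, Comm. Math. Phys. 20 (1971), pp.~301--323.

\bibitem[M{\o}Sk]{mosk} J.~S.~M{\o}ller, E.~Skibsted, \emph{Spectral theory of time-periodic many-body systems}, Adv. Math. 188 (2004), pp.~137--221.

\bibitem[Nak]{nak} S.~Nakamura, \emph{Asymptotic completeness for three-body Schr\"odinger equations with time-periodic potentials}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 33 (1986), pp.~379--402.

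\bibitem[RoSc]{rosc} I.~Rodnianski, W.~Schlag, \emph{Time decay for solutions of Schr\"odinger equations with rough and time-dependent potentials}, Invent. Math. 155 (2004), pp.~451--513.

\bibitem[Sig]{sig} I.~M.~Sigal, \emph{Mathematical foundations of quantum scattering theory for multiparticle systems}, Mem. Amer. Math. Soc. 16 (1978), no.~209.

\bibitem[SiSo]{siso} I.~M.~Sigal, A.~Soffer, \emph{The $N$-particle scattering problem: asymptotic completeness for short-range systems}, Ann. of Math. 126 (1987), pp.~35--108.

\bibitem[Ski]{ski} E.~Skibsted, \emph{Finite energy subspace for time-periodic Schr\"odinger operators}, preprint, arXiv:2602.05719.

\bibitem[SoWe]{sowe} A.~Soffer, M.~I.~Weinstein, \emph{Nonautonomous Hamiltonians}, J. Stat. Phys. 93 (1998), pp.~359--391.

\bibitem[Wei]{wei} S.~Weinberg, \emph{Systematic solution of multiparticle scattering problems}, Phys. Rev. 133 (1964), pp.~B232--B256.

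\bibitem[Yaj1]{yaj1} K.~Yajima, \emph{Scattering theory for Schr\"odinger equations with potentials periodic in time}, J. Math. Soc. Japan 29 (1977), pp.~729--743.

\bibitem[Yaj2]{yaj2} K.~Yajima, \emph{Boundedness of energy for $N$-body Schr\"odinger equations with time dependent small potentials}, preprint.

\bibitem[Zha]{zhao} Z.~Zhao, \emph{On Strichartz estimate for many body Schr\"odinger equation in the waveguide setting}, preprint, arXiv:2301.13429.

\end{thebibliography}
\end{document}
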